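\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\al}{{\alpha}}
\newcommand{\ph}{{\varphi}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\si}{{\sigma}}
\newcommand{\lm}{{\lambda}}

\begin{document}
\title[Three particles on graphs]
{Failure of asymptotic completeness for three particles on graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that asymptotic completeness fails for three particles on periodic graphs with bounded pair potentials of finite range, and for three particles with hard cores on $\Z$. For hard cores we also exhibit a threshold-free interval of dense point spectrum with eigenfunctions of arbitrarily slow decay.
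\\[2mm]
\noindent 2020 {\em Mathematics Subject Classification.}
Primary 81U10, 47A40; Secondary 39A12, 47B39, 81Q35.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

The decay of eigenfunctions and the classification of scattering states are the two central results in the theory of $N$-body Schr\"odinger operators. In this paper we show that, inside the essential spectrum, neither carries over to graphs. Both fail for three particles with interactions of finite range.\smallskip

In Euclidean space the picture is well understood. Agmon \cite{Ag82} proved exponential decay below the essential spectrum. Away from thresholds, eigenvalues have finite multiplicity and do not accumulate \cite{PSS81}, and their eigenfunctions decay exponentially \cite{FH82}. Short-range systems are asymptotically complete \cite{SS87,Gr90,DG97}, that is, every state eventually breaks up into freely moving bound clusters. For hard cores see \cite{Gri98}. Yafaev's counterexample \cite{Ya96} requires potentials that decay more slowly than $|x|^{-1/2}$.\smallskip

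Our starting point is the work of Keller and Pogorzelski \cite{KP21}, who established Agmon's estimates on general weighted graphs. Embedded eigenvalues of one-body operators on lattices are studied in \cite{Man,GL26}. For several particles the main obstacle is the lack of Galilei invariance. Mourre estimates for non-quadratic kinetic energies were investigated in \cite{De90,Ge91}, under additional hypotheses. Completeness is known in special cases, such as two magnons \cite{GS97}, the integrable Heisenberg chain \cite{BT77} and charge transfer models \cite{Zi97}. To our knowledge it has remained open whether three or more particles with short-range interactions are complete in general; see \cite{BDN16} for the corresponding problem in spin systems.\smallskip

We first state three concrete consequences of our work. The Laplacian of a locally finite graph with edge weights $b$ is
\[
\Delta f(x)=\sum_{y}b(x,y)(f(x)-f(y)).
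\]
Let $H$ be a three-particle operator and $H_0$ the same operator without interactions. Let $N_R$ be the set of configurations in which some two particles have distance at most $R$. We call a state $\psi$ \emph{anomalous} if, for all $R>0$ and all square summable $\ph$,
\begin{equation}\label{e:anom}
\lim_{t\to\infty}\|1_{N_R}e^{-itH}\psi\|=0
\qquad\mbox{and}\qquad
\lim_{t\to\infty}\langle e^{-itH_0}\ph,e^{-itH}\psi\rangle=0 .
\end{equation}
In such a state all particles separate, and yet they never become free. A nonzero anomalous state rules out asymptotic completeness, see Lemma~\ref{l:AC}.

\begin{theorem}\label{t:intro1}
For every $d\ge1$ there are a connected $\Z^d$-periodic graph with integer weights and a bounded, symmetric, periodic pair potential $V$ of finite range such that
\[
H=\Delta_1+\Delta_2+\Delta_3+\sum_{i<j}V(x_i,x_j)
\]
has a nonzero anomalous state. In particular, $H$ is not asymptotically complete. The same holds on the bosonic and on the fermionic subspace.
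\end{theorem}

The potential in Theorem~\ref{t:intro1} is tuned so that certain particles cannot pass each other. If the particles have hard cores, then the graph can be $\Z$ and the potentials can be arbitrary. A hard core is a Dirichlet condition on the indicated configurations. We write $\Delta$ for the standard Laplacian on $\Z$ and set $\Delta^{(2)}f(x)=2f(x)-f(x+2)-f(x-2)$.

\begin{theorem}\label{t:intro2}
Let $V_{ij}:\Z\to\R$ be finitely supported. Consider
\[
H=h_1+\Delta_2+h_3+\sum_{i<j}V_{ij}(x_i-x_j)
\]
on $\Z^3$ in one of the following situations:
\begin{itemize}
\item[(a)] $h_1=h_3=\eps\Delta^{(2)}$ with $0<\eps<1/2$, and hard cores on $|x_i-x_j|\le1$,
\item[(b)] $h_1=h_3=\Delta+\varrho(-1)^x$ with $\varrho>1$, and hard cores on $x_i=x_j$.
\end{itemize}
Then $H$ has a nonzero anomalous state and is not asymptotically complete.
\end{theorem}

We now turn to the decay of eigenfunctions. Here the simplest model suffices. Let $t_1,t_2,t_3>0$ be inverse masses and restrict $t_1\Delta_1+t_2\Delta_2+t_3\Delta_3$ to $\{x\in\Z^3\mid x_1<x_2<x_3\}$ with Dirichlet conditions. Fixing the total quasi-momentum $K$ gives an operator $H(K)$ on $\ell^2(\N^2)$, where $\N=\{1,2,\ldots\}$.

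\begin{theorem}\label{t:intro3}
Assume $t_2>t_1+t_3$ and let $J=(4t_1+4t_3,\,4t_2)$. For every $K$ the spectrum of $H(K)$ in $J$ is pure point and the eigenvalues are dense in $J$. Each of them has infinite multiplicity and, for every weight $w:\N^2\to[1,\infty)$ tending to infinity, has an eigenfunction which is not in $\ell^2(\N^2,w)$.
\end{theorem}

The interval $J$ contains no thresholds: the free dispersion relation has no critical value there, and neighboring particles do not form bound pairs. Thus the theorems of \cite{PSS81,FH82} fail on $\Z$, and Agmon estimates do not extend to non-threshold energies.\smallskip

The mechanism behind Theorems~\ref{t:intro1} and~\ref{t:intro2} is as follows. A light particle bounces between two heavy ones which move apart. In Euclidean space it slows down at each collision and finally no longer reaches them. On a periodic graph, momentum is conserved only modulo the dual lattice. At a Bragg momentum the light particle is therefore reflected at full speed and without recoil, and the collisions never stop.

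Several ideas come from other contexts. Our amplitudes are lattice versions of the modes of a cavity with a uniformly moving mirror \cite{Mo70}. The concentration of momentum resembles the wave attractors of \cite{CS20,DZ19}. The potential in Theorem~\ref{t:intro1} uses the caging effect of \cite{VMD98,Cr99}. The proof of Theorem~\ref{t:intro3} combines John's circle map \cite{Jo41} with the two involutions and orbit sums known from walks in the quarter plane \cite{FIM99,BM10}.

All our examples rely on total reflection in one space dimension. For $d\ge2$, the anomalous states of Theorem~\ref{t:intro1} are confined to a line. We do not decide completeness for the standard Laplacian on $\Z^d$ with bounded potentials.\smallskip

Section~\ref{s:setup} fixes the setting and collects the tools. In Section~\ref{s:approx} we solve the two-body reflection problem and build approximate generalized eigenfunctions from its solutions. They yield the main result, Theorem~\ref{t:main}, in Section~\ref{s:channel}. Section~\ref{s:appl} derives Theorems~\ref{t:intro1} and~\ref{t:intro2} from it and proves Theorem~\ref{t:intro3}.

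\section{Set up and Toolbox}\label{s:setup}

\subsection{Three-particle operators}

Particle $j\in\{1,2,3\}$ lives on $X_j=\Z\times F_j$ with $F_j$ finite. We call $x_j\in\Z$ its \emph{cell} and regard functions on $X_j$ as $\C^{F_j}$-valued functions on $\Z$. Its energy is a self-adjoint operator $h_j$ of finite range which commutes with the shift. The \emph{symbol} of $h_j$ is defined by
\[
h_j(e^{ikx}u)=e^{ikx}\hat h_j(k)u,\qquad u\in\C^{F_j}.
\]
On $\ell^2(X)$, $X=X_1\times X_2\times X_3$, we consider
\begin{equation}\label{e:H}
H=H_0+V_{12}+V_{23}+V_{13}+V_{123},\qquad H_0=h_1+h_2+h_3 .
\end{equation}
Here $V_C$ is a self-adjoint operator of finite range acting on the particles in $C$. It commutes with their simultaneous shift, and its matrix entries vanish when the cells of two particles in $C$ are far apart. Operators of finite range act on arbitrary functions through their matrices. Inner products are linear in the second argument.

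Hard cores fit into this setting. Let the $V_C$ be multiplication operators and let $D$ be the set of allowed configurations. Delete all matrix entries of $H$ between $D$ and $X\setminus D$. The result is again of the form \eqref{e:H}: where only one pair is close the deletion is a pair interaction, and the rest is absorbed into $V_{123}$. The new operator is reduced by $\ell^2(D)$ and agrees there with the Dirichlet restriction.

\subsection{Asymptotic completeness}

For $C\subseteq\{1,2,3\}$ with $\#C\ge2$, let $H_C$ be obtained from $H$ by keeping only the interactions within $C$. The operator of the particles in $C$ is a direct integral over their total quasi-momentum. Let $\mathcal B_C$ be the direct integral of the pure point subspaces of the fibers, tensored with the space of the remaining particle if there is one.

\begin{defi}
The operator $H$ is \emph{asymptotically complete} if for every $\psi$ there are $\ph\in\ell^2(X)$ and $\ph_C\in\mathcal B_C$ such that
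\[
\lim_{t\to\infty}\Big\|e^{-itH}\psi-e^{-itH_0}\ph-\sum_Ce^{-itH_C}\ph_C\Big\|=0 .
\]
\end{defi}

The same definition is used on $\Z^d$-periodic graphs and for hard cores, where functions are extended by zero. The next lemma holds in all these cases.

\begin{lemma}\label{l:AC}
An anomalous state with an expansion as in the definition is zero.
\end{lemma}
\begin{proof}
For $\ph_C\in\mathcal B_C$ we have
\[
\lim_{R\to\infty}\sup_t\|1_{X\setminus N_R}e^{-itH_C}\ph_C\|=0.
\]
This is clear for an eigenvector in a single fiber, and follows in general by density and dominated convergence. Hence, by \eqref{e:anom}, the inner product of $e^{-itH}\psi$ with each term of the expansion tends to zero. Thus $\|\psi\|^2=0$.
\end{proof}

\subsection{Wave packets}

We use the relative coordinates
\[
y=(y_1,y_2)=(x_2-x_1,\,x_3-x_2),\qquad L=y_1+y_2=x_3-x_1 .
\]
Let $P\subseteq\R^2$ be a compact rectangle with sides shorter than $\pi$, whose points we write as $p=(p_1,p_3)$. Let $E$ be a smooth real function near $P$ with $\nu:=(\partial_{p_3}-\partial_{p_1})E>0$. Fix $\kappa\in(0,1)$ such that $2\kappa\le\nu\le1/(2\kappa)$ on $P$.

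For a vector-valued function $g$ on $\Z^2$, let $\|g\|_L$ be its $\ell^2$-norm on the line $y_1+y_2=L$. We write $g\in\cS^\mu$ if $g(p,y)$ is smooth in $p\in P$, is supported in $\{y_1,y_2\ge-r\}$ for some $r$, and satisfies
\[
\|\partial_p^\beta g(p,\cdot)\|_L\le C_{\beta,\eps}(1+|L|)^{\mu+\eps}
\]
for all multi-indices $\beta$ and all $\eps>0$. Given $\chi\in C_c^\infty(\operatorname{int}P)$, we set
\[
[g]_t(x)=\int\chi(p)e^{i(p_1x_1+p_3x_3-tE(p))}g(p,y)\,dp,\qquad
n_g(t,L)=\sum_{x_3-x_1=L}|[g]_t(x)|^2 .
\]

\begin{lemma}[Wave packet estimates]\label{l:osc}
Let $g\in\cS^\mu$.
\begin{itemize}
\item[(a)] Unless $\kappa t\le L\le t/\kappa$, we have $n_g(t,L)\le C_N(1+|t|+|L|)^{-N}$ for all $N$.
\item[(b)] For $t\ge1$ and $\eps>0$, we have $\|[g]_t\|\le C_\eps t^{\mu+\eps}$.
\item[(c)] We have $\int_\R n_g(t,L)\,dt=(2\pi)^2\int|\chi(p)|^2\|g(p,\cdot)\|_L^2\,\nu(p)^{-1}dp$.
\end{itemize}
\end{lemma}
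\begin{proof}
With $K=p_1+p_3$ the phase is $Kx_1+p_3L-tE$, and $K$ ranges over an interval shorter than $2\pi$.

(a) Along the lines $K=\mathrm{const}$ the phase has derivative $L-t\nu$. Recall that $L$ is bounded below on the support of $g$. So, in the given region, $|L-t\nu|$ is at least a positive multiple of $|t|+|L|$ once this sum is large. Integrate by parts repeatedly along these lines, and then apply Parseval's identity in $K$ to sum over $x_1$.

(b) By (a) it suffices to consider $\kappa t\le L\le t/\kappa$. Multiply $g$ by a cut-off in $\operatorname{int}P$ which equals one on the support of $\chi$, and expand the product as $\sum_{k\in\Z^2}g_k(y)e^{ik\cdot p}$. Then $\|g_k\|_L\le C(1+|k|)^{-3}t^{\mu+\eps}$ and
\[
[g]_t(x)=\sum_kg_k(y)f_t\big((x_1,x_3)+k\big),\qquad f_t(z)=\int\chi e^{i(p\cdot z-tE)}dp .
\]
Since $\|f_t\|_{\ell^2(\Z^2)}=2\pi\|\chi\|_2$, the triangle inequality gives the claim.

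(c) The map $p\mapsto(K,E)$ is injective on $P$ with Jacobian $\nu$. Apply Parseval's identity in $K$ and Plancherel's theorem in $E$.
\end{proof}

\subsection{Generalized eigenfunctions}

The following fact is standard, see e.g.\ \cite{LT16}. We include the short argument.

\begin{lemma}\label{l:gen}
Let $A$ be a bounded self-adjoint operator of finite range on $\ell^2(\N^2)$. The spectral measures of $A$ are carried by the set of $E$ for which $A\psi=E\psi$ has a nonzero polynomially bounded solution.
\end{lemma}
\begin{proof}
Let $\mu_{yz}=\langle\delta_y,1_{(\cdot)}(A)\delta_z\rangle$ and $\mu=\sum_y|y|^{-3}\mu_{yy}$. All spectral measures are absolutely continuous with respect to $\mu$. For $\mu$-almost every $E$, the matrix $G(y,z)=(d\mu_{yz}/d\mu)(E)$ is positive semidefinite and satisfies $\sum_y|y|^{-3}G(y,y)=1$ and $AG=EG$. Hence $|G(y,z)|^2\le|y|^3|z|^3$, and some column of $G$ is a nonzero solution.
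\end{proof}

\section{Approximate generalized eigenfunctions}\label{s:approx}

In this section we describe a particle which is reflected back and forth between two others. We first state the assumptions, then treat a single reflection, and finally match the two reflections.

\subsection{The assumptions}

Let $H$ be as in \eqref{e:H}. Throughout this section we assume the following.

\begin{itemize}
\item[(A)] \emph{Two bands of the middle particle cross.} Near $k=0$ there are smooth unit vectors $u_\pm(k)$ with $\hat h_2(k)u_\pm(k)=\lm_\pm(k)u_\pm(k)$, where $\lm_\pm(0)=0$ and $\lm_\pm'(0)=\pm c$ for some $c>0$.
\item[(B)] \emph{The outer particles are slow.} For $j=1,3$ there are smooth unit vectors $u_j(p)$ on an open interval $I_j$ with $\hat h_j(p)u_j(p)=\omega_j(p)u_j(p)$. The velocities $v_j=\omega_j'$ satisfy $-c<v_1(p_1)<v_3(p_3)<c$ on $I_1\times I_3$.
\item[(C)] \emph{No other outcome of a collision is possible.} For $j=1,3$ and $p\in I_j$, the matrix
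\[
m(q)=\hat h_j(p-q)\otimes1+1\otimes\hat h_2(q)-\omega_j(p)
\]
is invertible for $q\in\R\setminus2\pi\Z$, and $m(0)$ has a two-dimensional kernel.
\item[(D)] \emph{Neighbors cannot pass each other.} There is a shift-invariant set $S_1\subseteq X_1\times X_2$ such that $\ell^2(S_1)$ reduces $h_1+h_2+V_{12}$. It contains all points with $x_2-x_1$ large and no point with $x_1-x_2$ large. The same holds for the pair $(2,3)$, with $x_3-x_2$ in place of $x_2-x_1$.
\end{itemize}

We abbreviate $u_\pm=u_\pm(0)$. These two vectors are orthogonal by continuity. The speeds of the middle particle relative to the outer ones are
\[
d_j^\pm=c\mp v_j>0,\qquad j=1,3.
\]

\subsection{Total reflection}

\begin{lemma}[Reflected solutions]\label{l:refl}
After shrinking $I_1$, there are functions
\[
\Phi_1(p,n)=1_{\{n\ge1\}}\sum_\pm a_1^\pm(p)\,u_1(p)\otimes u_\pm+w_1(p,n),\qquad n\in\Z,
\]
smooth in $p\in I_1$, such that
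\[
\big(h_1+h_2+V_{12}-\omega_1(p)\big)\big(e^{ipx_1}\Phi_1(p,x_2-x_1)\big)=0
\]
and
\begin{equation}\label{e:flux}
d_1^+|a_1^+|^2=d_1^-|a_1^-|^2\neq0 .
\end{equation}
Moreover, $w_1(p,n)=0$ for $n<-r$ and $|\partial_p^kw_1(p,n)|\le C_ke^{-\delta n}$ for some $r,\delta>0$ and all $k$. The same holds for the pair $(2,3)$, with a solution $e^{ipx_3}\Phi_3(p,x_3-x_2)$, coefficients $a_3^\pm$ and remainder $w_3$.
\end{lemma}

\begin{proof}
We treat the pair $(1,2)$. For the other pair, replace $q$ by $-q$ below.

Fix $p\in I_1$. On functions $e^{ipx_1}\Phi(x_2-x_1)$, the operator $h_1+h_2+V_{12}-\omega_1(p)$ acts on $\Phi$ as a Hermitian matrix of finite range. By (D) we may restrict it to a set $S$ which differs from $\N\times F_1\times F_2$ in finitely many points. Call the restriction $M$. For large $n$, it acts as the convolution
\[
(m\Phi)(n)=\sum_zm_z\Phi(n+z),\qquad \sum_zm_ze^{iqz}=m(q).
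\]
The space $Z=\ker m(0)$ has the orthonormal basis $u_1\otimes u_\pm$. Differentiating the eigenvalue equations in (A) and (B) shows that the Hermitian form $\langle\cdot,m'(0)\cdot\rangle$ on $Z$ is diagonal in this basis, with entries $d_1^+$ and $-d_1^-$. In particular it is nondegenerate. Hence $\det m$ has a zero of order two at $0$, and $m^{-1}$ has a simple pole there whose residue maps into $Z$.

By (C) we can choose $\delta>0$ such that $\det m$ has no other zero modulo $2\pi$ in $|\operatorname{Im}q|\le\delta$. The same $\delta$ works for all nearby $p$. Let
\[
Y_\pm=\{\Phi\mid e^{\pm\delta n}\Phi\in\ell^2(S)\}.
\]
Up to finitely many rows and columns, $M$ on $Y_+$ is similar to the block Toeplitz operator with the invertible symbol $m(\cdot+i\delta)$. It is therefore Fredholm. So its range is the annihilator of $\mathcal N=\{\Phi\in Y_-\mid M\Phi=0\}$.

Let $\Phi\in\mathcal N$, extended by zero. Then $f=m\Phi$ is finitely supported and
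\[
\Phi(n)=\frac1{2\pi}\int_{-\pi-i\delta}^{\pi-i\delta}e^{iqn}m(q)^{-1}\hat f(q)\,dq .
\]
Moving the contour to $\operatorname{Im}q=\delta$ gives a vector $\Phi(\infty)\in Z$ with $\Phi-1_S\Phi(\infty)\in Y_+$. Let $Z_0\subseteq Z$ be the space of all these vectors.

For $a\in Z$, the function $M(1_Sa)$ is finitely supported. Since $M\Phi=0$, we may remove a finitely supported part from $1_Sa$ and obtain
\begin{align*}
\langle\Phi,M(1_Sa)\rangle&=\lim_{n\to\infty}\langle\Phi,m(1_{(n,\infty)}a)\rangle\\
&=\Big\langle\Phi(\infty),\sum_zz\,m_za\Big\rangle=-i\langle\Phi(\infty),m'(0)a\rangle .
\end{align*}
Now $a\in Z_0$ if and only if $M(1_Sa)\in MY_+$. By the last formula this holds if and only if $a$ is orthogonal to $Z_0$ for the form $\langle\cdot,m'(0)\cdot\rangle$. Thus $Z_0$ is its own orthogonal complement in the two-dimensional space $Z$. So it is an isotropic line, which gives a solution satisfying \eqref{e:flux}.

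Finally, the maps
\[
\C^2\oplus Y_+\to Y_+,\qquad(a^+,a^-,w)\mapsto M\Big(1_S\sum_\pm a^\pm u_1\otimes u_\pm+w\Big)
\]
form a smooth family of Fredholm operators in $p$. The dimension of the kernel is upper semicontinuous, hence constant on some open subinterval. There the kernels form a smooth vector bundle. A local section with $(a^+,a^-)\ne0$ has the required properties.
\end{proof}

\subsection{Matching the reflections}

Choose a rectangle $P\subseteq I_1\times I_3$ as in Section~\ref{s:setup} and put $E(p)=\omega_1(p_1)+\omega_3(p_3)$. Then $\nu=v_3-v_1>0$. Define the operator $M=M(p)$ on functions of $y$ by
\[
(H-E(p))\big(e^{i(p_1x_1+p_3x_3)}g(y)\big)=e^{i(p_1x_1+p_3x_3)}(Mg)(y),
\]
and define $M_0$ in the same way from $H_0$. Both have finite range and depend smoothly on $p$. Let $T$ be the shift of the middle particle by one cell. It acts by $Tg(y)=g(y_1+1,y_2-1)$.

\begin{pro}[Approximate eigenfunctions]\label{p:approx}
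There is $\Psi\in\cS^0$ such that
\begin{itemize}
\item[(a)] $M\Psi\in\cS^{-3/2}$,
\item[(b)] $(T-1)\Psi\in\cS^{-1/2}$ and $1_{N_R}\Psi\in\cS^{-1/2}$ for every $R$,
\item[(c)] $C^{-1}\le\|\Psi(p,\cdot)\|_L\le C$ for some $C$, all $p\in P$ and all large $L$.
\end{itemize}
\end{pro}

\begin{proof}
\emph{Step 1: Free solutions.} Set
\[
\si_\pm(y)=d_3^\pm y_1+d_1^\pm y_2=\xi_\pm\cdot x,\qquad\xi_\pm=(-d_3^\pm,\,d_3^\pm-d_1^\pm,\,d_1^\pm).
\]
On $\N^2$, both $\si_\pm$ are comparable to $L$. A direct computation gives $\xi_\pm\cdot(v_1,\pm c,v_3)=0$.

The Bloch wave $e^{ik\cdot x}u_1(k_1)\otimes u_\pm(k_2)\otimes u_3(k_3)$ is a generalized eigenfunction of $H_0$ for $\omega_1(k_1)+\lm_\pm(k_2)+\omega_3(k_3)$. At $k=(p_1,0,p_3)$, the derivative of this eigenvalue in direction $\xi_\pm$ vanishes. Applying $-i\xi_\pm\cdot\nabla_k$, we therefore get
\begin{equation}\label{e:free}
M_0U_\pm=0,\qquad M_0(\si_\pm U_\pm+U_\pm')=0,
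\end{equation}
where $U_\pm=u_1\otimes u_\pm\otimes u_3$ and the vectors $U'_\pm$ are smooth in $p$ and independent of $y$.

\emph{Step 2: The exponent.} By \eqref{e:flux} there are smooth real functions $\theta_j$ with
\[
a_j^+/a_j^-=e^{i\theta_j}(d_j^+/d_j^-)^{-1/2},\qquad j=1,3.
\]
Since $v_1<v_3$, we have
\[
\Lambda:=\frac{d_1^+d_3^-}{d_1^-d_3^+}=\frac{(c-v_1)(c+v_3)}{(c+v_1)(c-v_3)}>1 .
\]
So we can define
\[
\al=\frac{\theta_1-\theta_3}{\log\Lambda},\qquad\gamma=-\frac12+i\al,\qquad A_-=1,\qquad A_+=e^{i\theta_1}(d_1^-/d_1^+)^{i\al}.
\]
Then $A_+(d_j^+/d_j^-)^{i\al}=e^{i\theta_j}$ for both $j=1$ and $j=3$. After multiplying $\Phi_1$ and $\Phi_3$ by smooth nonvanishing functions of $p\in P$, we may thus assume
\begin{equation}\label{e:match}
a_j^\pm=A_\pm(d_j^\pm)^\gamma,\qquad j=1,3 .
\end{equation}

\emph{Step 3: Definition of $\Psi$.} Let $\Psi=B+B_1+B_3$, where
\begin{align*}
B(y)&=1_{\N^2}(y)\sum_\pm A_\pm\big(\si_\pm(y)^\gamma U_\pm+\gamma\,\si_\pm(y)^{\gamma-1}U_\pm'\big),\\
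B_1(y)&=1_{\N}(y_2)\,y_2^\gamma\,w_1(y_1)\otimes u_3,\\
B_3(y)&=1_{\N}(y_1)\,y_1^\gamma\,u_1\otimes w_3(y_2).
\end{align*}
Below, $O(L^\mu)$ denotes a term whose $p$-derivatives of every order are bounded by $C_\eps L^{\mu+\eps}$ for all $\eps>0$. The $\eps$ absorbs the logarithms which arise from differentiating $\gamma$.

The line $y_1+y_2=L$ meets $\N^2$ in $L-1$ points. On them $B=O(L^{-1/2})$, so $B\in\cS^0$. The exponential decay of $w_j$ gives $B_1,B_3\in\cS^{-1/2}$. As $U_\pm$ are orthonormal and $|A_\pm|=1$,
\[
\|\Psi\|_L^2=\sum_{y\in\N^2,\;y_1+y_2=L}\big(\si_+(y)^{-1}+\si_-(y)^{-1}\big)+o(1)
\]
uniformly in $p$, which proves (c). Furthermore, $(T-1)B=O(L^{-3/2})$ except at the two ends of each line. For large $L$, the set $N_R$ contains a bounded number of points of each line. This proves (b).

\emph{Step 4: The error.} It suffices to prove (a) for large $L$. Enlarge $r\geq 1$ so that it bounds the ranges of $M$, $M_0$ and all interactions in the variables $y$. Then $M\Psi$ is supported in $\{y_1,y_2\ge-2r\}$, and $V_{13}$ and $V_{123}$ do not contribute.

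We consider $y_1\le y_2$; the other half is symmetric. Here $y_2\ge L/2$. So $V_{23}$ does not contribute either, and $MB_3=O(L^{-N})$ for all $N$. In what follows, $z$ ranges over $\{|z_1|,|z_2|\le r\}$.

Suppose first that $y_1>2r$, so that $M$ acts as $M_0$ at $y$. By Taylor's formula,
\[
B(y+z)=\sum_\pm A_\pm\Big(\si_\pm(y)^\gamma U_\pm+\gamma\si_\pm(y)^{\gamma-1}\big(\si_\pm(z)U_\pm+U_\pm'\big)\Big)+O(L^{-5/2}).
\]
As a function of $z$, the sum is annihilated by $M_0$ because of \eqref{e:free}. Hence $MB(y)=O(L^{-5/2})$. Moreover, $M_0$ annihilates both $\Phi_1\otimes u_3$ and its constant part at $y$, and hence also $w_1\otimes u_3$. Since $(y_2+z_2)^\gamma=y_2^\gamma+O(L^{-3/2})$, we get $MB_1(y)=e^{-\delta y_1}O(L^{-3/2})$.

Suppose now that $|y_1|\le2r$. Then $\si_\pm(y+z)^\gamma=(d_1^\pm)^\gamma y_2^\gamma+O(L^{-3/2})$, and \eqref{e:match} yields
\[
\Psi(y+z)=y_2^\gamma\,\Phi_1(y_1+z_1)\otimes u_3+O(L^{-3/2}).
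\]
By Lemma~\ref{l:refl}, the first term is annihilated by $M$ at $z=0$. Hence $M\Psi(y)=O(L^{-3/2})$.

Summing squares along a line, the terms $O(L^{-5/2})$ contribute an element of $\cS^{-2}$ and the remaining terms an element of $\cS^{-3/2}$. This proves (a).
\end{proof}

\section{A new scattering channel}\label{s:channel}

We now superpose the approximate eigenfunctions and apply Cook's method. The result is a wave operator whose range is orthogonal to all the usual channels.

\begin{thm}[Anomalous channel]\label{t:main}
Let $H$ be as in \eqref{e:H} and assume \emph{(A)--(D)}. Then there are a rectangle $P\subseteq I_1\times I_3$ and a bounded operator $W:L^2(P)\to\ell^2(X)$ with the following properties.
\begin{itemize}
\item[(a)] $W$ is bounded below, and $HW=WE$ for $E(p)=\omega_1(p_1)+\omega_3(p_3)$.
\item[(b)] Every $\psi$ in the range of $W$ is anomalous and satisfies
\[
\lim_{t\to\infty}\|1_{\{x_1<x_2<x_3\}}e^{-itH}\psi\|=\|\psi\| .
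\]
\end{itemize}
In particular, $H$ is not asymptotically complete.
\end{thm}

\begin{proof}
Let $\Psi$ be given by Proposition~\ref{p:approx}, let $\chi\in C_c^\infty(\operatorname{int}P)$ and put $\psi_t=[\Psi]_t$. By Lemma~\ref{l:osc}~(a), the map $t\mapsto\psi_t$ is continuously differentiable in $\ell^2(X)$, and
\[
\frac{d}{dt}e^{itH}\psi_t=ie^{itH}[M\Psi]_t .
\]
By Lemma~\ref{l:osc}~(b), the right-hand side has norm at most $C_\eps t^{-3/2+\eps}$. Hence the limit
\[
W\chi=\lim_{t\to\infty}e^{itH}\psi_t
\]
exists, and $\|e^{-itH}W\chi-\psi_t\|\to0$. Shifting the time shows $e^{-isH}W\chi=W(e^{-isE}\chi)$.

(a) By Lemma~\ref{l:osc}~(c) and Proposition~\ref{p:approx}~(c), there is $C$ independent of $\chi$ such that, for all large $L$,
\[
C^{-1}\|\chi\|_2^2\le\int_\R n_\Psi(t,L)\,dt\le C\|\chi\|_2^2 .
\]
Sum the lower bound over $R\le L\le2R$, where $R\in\N$. By Lemma~\ref{l:osc}~(a), the times outside of $[\kappa R,2R/\kappa]$ contribute $o(1)$ as $R\to\infty$. Thus
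\[
C^{-1}R\|\chi\|_2^2\le\int_{\kappa R}^{2R/\kappa}\|\psi_t\|^2dt+o(1).
\]
In the same way,
\[
\int_R^{2R}\|\psi_t\|^2dt\le\sum_{\kappa R\le L\le2R/\kappa}\int_\R n_\Psi(t,L)\,dt+o(1)\le\frac{2CR}{\kappa}\|\chi\|_2^2+o(1).
\]
Divide by $R$ and use $\|\psi_t\|\to\|W\chi\|$. This gives
\[
\frac{\kappa}{2C}\|\chi\|_2^2\le\|W\chi\|^2\le\frac{2C}{\kappa}\|\chi\|_2^2 .
\]
So $W$ extends to $L^2(P)$ and satisfies (a).

(b) By density it suffices to consider smooth $\chi$. Proposition~\ref{p:approx}~(b) and Lemma~\ref{l:osc}~(b) give
\[
\|1_{N_R}\psi_t\|\to0,\qquad\|(T-1)\psi_t\|\to0 .
\]
The first limit is the first condition in \eqref{e:anom}. It also gives the statement on the order of the particles, since $\Psi$ is supported in $\{y_1,y_2\ge-r\}$. Next, $T$ commutes with $H_0$, so for every $\ph\in\ell^2(X)$
\[
\langle e^{-itH_0}(T^*-1)\ph,\psi_t\rangle=\langle e^{-itH_0}\ph,(T-1)\psi_t\rangle\to0 .
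\]
As $T$ has no eigenvalues, the range of $T^*-1$ is dense. This proves the second condition in \eqref{e:anom}.

The last statement follows from Lemma~\ref{l:AC}.
\end{proof}

\begin{rem}
Since $E$ has no critical points, the range of $W$ lies in the absolutely continuous subspace of $H$. The proof of (b) works for any family of unitaries commuting with $T$ in place of $e^{-itH_0}$. So completeness cannot be restored by modifying the free evolution with a function of the momenta, as one does for long-range potentials.
\end{rem}

\section{Applications}\label{s:appl}

This section contains the proofs of the three theorems from the introduction. For the first two we only have to check the assumptions of Theorem~\ref{t:main}. Adding a constant to $h_j$ does not affect \eqref{e:anom}, and we do so freely. The following criterion covers all our examples.

\begin{lemma}\label{l:check}
Suppose that
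\[
\hat h_2(k)=c\begin{pmatrix}0&1-e^{-ik}\\1-e^{ik}&0\end{pmatrix},\qquad c>0,
\]
and $h_1=h_3$. Suppose that $\hat h_1(p)$ has a simple eigenvalue $\omega(p)$ which is smooth, $2\pi$-periodic and not constant, and that
\[
|\omega(p)-\omega(p')|\le c'|e^{ip}-e^{ip'}|\qquad\mbox{for some }c'<c.
\]
If all other eigenvalues of $\hat h_1$ have distance greater than $2c$ from the range of $\omega$, then \emph{(A)}, \emph{(B)} and \emph{(C)} hold.
\end{lemma}
\begin{proof}
For (A) take $\lm_\pm(k)=\pm2c\sin(k/2)$ and $u_\pm(k)=2^{-1/2}(1,\mp ie^{ik/2})$. The function $\omega'$ is not constant and is bounded by $c'$ in modulus, which gives (B). Two eigenvalues of $m(q)$ are
\[
\omega(p-q)-\omega(p)\pm c|1-e^{iq}|,
\]
and they vanish exactly for $q\in2\pi\Z$. The other eigenvalues never vanish. This is (C).
\end{proof}

\subsection{Hard cores on the integers}

\begin{proof}[Proof of Theorem~\ref{t:intro2}]
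Group $\Z$ into the cells $\{2x,2x+1\}$. Conjugate the middle particle with multiplication by $(-1)^x$ on the site $2x$ and by $(-1)^{x+1}$ on the site $2x+1$. Then $\Delta-2$ has the symbol of Lemma~\ref{l:check} with $c=1$.

In case (a), restrict the outer particles to the even sites. This subspace reduces $H$ and $H_0$. Up to a constant there is the single band $\omega(p)=-2\eps\cos p$, and we can take $c'=2\eps<1$.

In case (b), the bands are, up to a constant, $\pm\omega$ with $\omega(p)=(\varrho^2+2+2\cos p)^{1/2}$. Their ranges have distance $2\varrho>2$, and we can take $c'=1/\varrho<1$.

In both cases no particle can jump over the hard core of another one, so (D) holds. Apply Theorem~\ref{t:main} to the operator in which the entries between the allowed set $D$ and its complement are deleted. For an anomalous state $\psi$,
\[
\|1_{X\setminus D}\psi\|=\|1_{X\setminus D}e^{-itH}\psi\|\to0,
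\]
because $X\setminus D\subseteq N_R$ for some $R$. Hence the range of $W$ lies in $\ell^2(D)$.
\end{proof}

\subsection{Bounded potentials on periodic graphs}

We now replace the hard core by destructive interference. On a suitable invariant subspace, a multiplication operator acts as a hopping term. So a bounded potential can remove an edge.

\begin{proof}[Proof of Theorem~\ref{t:intro1}]
\emph{The graph.} The vertices are the tuples $(x,n,\tau,s,\si)$ with $x\in\Z$, $n\in\Z^{d-1}$, $\tau\in\{\mathrm l,\mathrm h\}$ and $s,\si\in\{\pm1\}$. Let
\[
\beta_{\mathrm l}=2,\quad\mu_{\mathrm l}=4,\qquad\beta_{\mathrm h}=1,\quad\mu_{\mathrm h}=7 .
\]
For all values of the variables we join
\begin{itemize}
\item $(x,n,\tau,s,\si)$ and $(x+1,n,\tau,s',\si s')$ with weight $\beta_\tau$,
\item $(x,n,\tau,1,1)$ and $(x,n,\tau,1,-1)$ with weight $\mu_\tau$,
\item $(x,n,\mathrm l,s,\si)$ and $(x,n,\mathrm h,s',\si')$ with weight $1$,
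\item $(x,n,\tau,s,\si)$ and $(x,n',\tau,s,\si')$ with weight $1$ if $|n-n'|=1$.
\end{itemize}
This graph is connected, locally finite and $\Z^d$-periodic. The pair potential between $(x,n,\tau,s,\si)$ and $(x',n',\tau',s',\si')$ is
\[
V=-(\mu_\tau s+\mu_{\tau'}s')\qquad\mbox{if }n=n'\mbox{ and }|x-x'|\le1,
\]
and $V=0$ otherwise.

\emph{An invariant subspace.} Let $\mathcal H_\tau$ be the space of functions $\si g(x,s)$ supported on $n=0$ and the given value of $\tau$. The last two kinds of edges act on $\mathcal H_\tau$ as a constant, since these functions are odd in $\si$. Hence $\mathcal H_\tau$ reduces $\Delta$, and up to a constant
\[
\Delta g(x,s)=\mu_\tau s\,g(x,s)-\beta_\tau\sum_{s'}\big(s'g(x+1,s')+s\,g(x-1,s')\big).
\]
In terms of $g_\pm(x)=2^{-1/2}(g(x,1)\pm g(x,-1))$ this reads
\begin{align*}
(\Delta g)_+(x)&=\mu_\tau g_-(x)-2\beta_\tau g_-(x+1),\\
(\Delta g)_-(x)&=\mu_\tau g_+(x)-2\beta_\tau g_+(x-1).
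\end{align*}
So we obtain a chain with sites $(x,\pm)$. The bonds inside a cell come from multiplication by $\mu_\tau s$, and the other bonds join $(x,+)$ to $(x+1,-)$.

The subspace $\mathcal H_{\mathrm h}\otimes\mathcal H_{\mathrm l}\otimes\mathcal H_{\mathrm h}$ reduces $H$ and $H_0$, and on it $H$ has the form \eqref{e:H}. The middle particle has the symbol of Lemma~\ref{l:check} with $c=4$. The outer particles have the bands $\pm\omega$ with $\omega(p)=|7-2e^{ip}|\in[5,9]$. Their ranges have distance $10>2c$, and we can take $c'=2$. Thus (A), (B) and (C) hold.

\emph{Assumption (D).} If $|x_1-x_2|\le1$, then $V$ cancels the bonds inside the cells for both particles. Assign the label $\ell=x$ to the sites $(x,+)$ and $(x+1,-)$. Bonds between cells preserve the label. Bonds inside a cell change it by one and preserve the cell. So a bond leaving $S_1=\{\ell_2>\ell_1\}$ lies inside a cell and ends at a configuration with $\ell_1=\ell_2$. There $|x_1-x_2|\le1$, so this bond is cancelled. Hence $\ell^2(S_1)$ reduces the pair operator. The same argument applies to the pair $(2,3)$.

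Theorem~\ref{t:main} now provides an anomalous state $\psi\ne0$. All permutations of $\psi$ are anomalous as well. By Theorem~\ref{t:main}~(b), their time evolutions are asymptotically supported in disjoint sets, so they are mutually orthogonal. Thus the symmetrization and the antisymmetrization of $\psi$ are nonzero anomalous states.
\end{proof}

\subsection{Dense point spectrum and slowly decaying eigenfunctions}

We come to the model of Theorem~\ref{t:intro3}. Writing functions as $e^{iKx_2}\psi(y)$, we find that $2(t_1+t_2+t_3)-H(K)$ is the Dirichlet restriction to $\N^2$ of
\begin{align*}
A\psi(y)={}&t_1\big(\psi(y+e_1)+\psi(y-e_1)\big)+t_3\big(\psi(y+e_2)+\psi(y-e_2)\big)\\
&+t_2\big(e^{iK}\psi(y+e_1-e_2)+e^{-iK}\psi(y-e_1+e_2)\big).
\end{align*}
The symbol of $A$ is
\[
a(\theta,\ph)=2t_1\cos\theta+2t_3\cos\ph+2t_2\cos(K+\theta-\ph),
\]
and $J$ corresponds to the energies $E$ with $|E|<2(t_2-t_1-t_3)$. We consider only such $E$. The spectral type is governed by a circle map on the curve $\{a=E\}$.

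\begin{lemma}\label{l:circle}
The curve $\{a=E\}$ is the disjoint union of the graphs $\theta=\theta_\pm(\ph)$ of two orientation preserving circle diffeomorphisms. The map $f=\theta_+^{-1}\circ\theta_-$ is smoothly conjugate to a rotation. The angle $\rho(E)$ of this rotation is continuous and strictly increasing in $E$.
\end{lemma}
\begin{proof}
Let $k=K+\theta-\ph$. Then $a>E$ for $k=0$ and $a<E$ for $k=\pm\pi$. In each variable separately, $a$ is a sinusoid plus a constant. So for fixed $\ph$ there is exactly one solution $\theta_+(\ph)$ with $k\in(0,\pi)$ and one solution $\theta_-(\ph)$ with $k\in(-\pi,0)$. At these solutions $\pm\partial_\theta a<0$, and $|\partial_\theta a|$ has the same value at both. For fixed $\theta$ the same reasoning gives $\pm\partial_\ph a>0$, again with equal absolute values. Hence $\theta_\pm'>0$.

The measure $\mu=d\ph/|\partial_\theta a|$ is the same on both graphs, and both maps $\theta_\pm$ send it to $d\theta/|\partial_\ph a|$. Therefore $f$ preserves $\mu$. In the coordinate $s$ with $ds$ proportional to $\mu$ and total length $2\pi$, the map $f$ is a translation by an angle $\rho(E)$ which is continuous in $E$.

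By the signs of $\partial_\theta a$, the lift of $\theta_-$ increases strictly with $E$ and that of $\theta_+$ decreases strictly. So for $E'>E$, the lift of the map belonging to $E'$ is bounded below by $s\mapsto s+\rho(E)+\eps$ for some $\eps>0$. Thus $\rho(E')>\rho(E)$.
\end{proof}

The lemma shows that $a$ has no critical value in the energy range considered. Moreover, at fixed pair momentum, two neighboring particles are described by a half-line Jacobi matrix with constant nonzero hopping and no potential. It has no eigenvalues. This justifies the comment on thresholds in the introduction.

\begin{proof}[Proof of Theorem~\ref{t:intro3}]
For a complex measure $\eta$ on the circle with smooth density, let
\[
u_\eta^\pm(y)=\int e^{i(\theta_\pm(\ph)y_1+\ph y_2)}\,d\eta(\ph).
\]
Then $Au^\pm_\eta=Eu^\pm_\eta$ on $\Z^2$. Since $\theta_\pm'>0$, the phase is nonstationary for nonzero $y$ with $y_1,y_2\ge0$. So $u_\eta^\pm$ decays faster than any power on the closed quadrant.

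\emph{Rational angles.} Let $\rho(E)\in2\pi\mathbb Q$. Then $f$ has finite order. Hence the measures $\eta$ with $f_*\eta=\eta$ which vanish on a fixed, sufficiently short interval form an infinite-dimensional space. For such $\eta$, let $\psi=u_\eta^+-u_\eta^-$. Clearly $\psi=0$ on $y_1=0$. Since $\theta_-=\theta_+\circ f$, also $\psi=0$ on $y_2=0$. So $\psi|_{\N^2}$ is a square summable solution of the Dirichlet problem.

The values $\psi(1,n)$, $n\ge1$, are Fourier coefficients of $(e^{i\theta_+}-e^{i\theta_-})\eta$. If they all vanish, then the density of this measure lies in the Hardy space $H^2$. As it vanishes on an interval, it is zero by the theorem of F.\ and M.\ Riesz. Since $e^{i\theta_+}\ne e^{i\theta_-}$ everywhere, this forces $\eta=0$. Thus $E$ is an eigenvalue of infinite multiplicity.

\emph{Irrational angles.} Let $\rho(E)\notin2\pi\mathbb Q$ and let $\psi$ be a polynomially bounded solution of the Dirichlet problem, extended by zero. Then $g=(A-E)\psi$ is supported on the points $(0,n)$ and $(n,0)$ with $n\ge1$. Define the distributions
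\[
D_1(\eta)=\sum_{n\ge1}\overline{g(0,n)}\int e^{in\ph}d\eta(\ph),\qquad
D_2(\eta)=\sum_{n\ge1}\overline{g(n,0)}\int e^{in\theta}d\eta(\theta).
\]
By the decay of $u_\eta^\pm$ we may sum by parts and get
\[
D_1(\eta)+D_2((\theta_\pm)_*\eta)=\langle g,u_\eta^\pm\rangle=\langle\psi,(A-E)u^\pm_\eta\rangle=0 .
\]
Using both signs and $\theta_-=\theta_+\circ f$, we obtain $D_1(f_*\eta)=D_1(\eta)$ for all $\eta$. For $l\in\Z\setminus\{0\}$, the measure $e^{ils}ds$ is an eigenvector of $f_*$ with eigenvalue $e^{-il\rho(E)}\ne1$, so $D_1$ vanishes on it. Hence $D_1(\eta)$ is a constant multiple of $\int d\eta$. As $D_1(d\ph)=0$, we conclude $D_1=0$. This means
\[
t_1\psi(1,n)+t_2e^{iK}\psi(1,n-1)=0,\qquad n\ge1 .
\]
Since $\psi(1,0)=0$, we get $\psi(1,\cdot)=0$. The eigenvalue equation on the line $y_1=1$ now gives the same recursion for $\psi(2,\cdot)$, and by induction $\psi=0$.

\emph{Conclusion.} By Lemma~\ref{l:circle}, the energies with $\rho(E)\in2\pi\mathbb Q$ form a countable dense set. They are eigenvalues of infinite multiplicity, and by Lemma~\ref{l:gen} they carry the spectral measures in the interval. So the spectrum in $J$ is pure point.

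Finally, suppose that an eigenspace is contained in $\ell^2(\N^2,w)$ for a weight $w$ tending to infinity. By the closed graph theorem, its unit ball is bounded in $\ell^2(\N^2,w)$ and therefore compact in $\ell^2(\N^2)$. This contradicts the infinite multiplicity.
\end{proof}

\end{document}
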